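\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[Local Birkhoff conjecture for magnetic billiards]
{Local Birkhoff conjecture for magnetic billiards on the plane, sphere and hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The disc is conjectured to be the only convex table whose billiard is integrable in a non-zero constant magnetic field. We prove this conjecture for tables close to a disc, on all surfaces of constant curvature, in weak and in strong fields. No algebraic or global first integral is assumed: it suffices to have one curve of periodic points for every period $q\ge q_0$, where $q_0$ is fixed but arbitrary. In particular, a nearly circular totally integrable billiard in a strong field is circular. The proof passes to a formal complex table and then uses $p$-adic analysis.
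\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Sigma$ be the Euclidean plane, the sphere or the hyperbolic plane, and let $\Omega\subset\Sigma$ be a convex domain with boundary $\gamma$. In a magnetic field of constant magnitude $\beta$ a particle of unit speed follows a \emph{Larmor curve}, that is, a curve of geodesic curvature $\beta$. Elastic reflections at $\gamma$ turn this motion into the magnetic billiard \cite{RB}, \cite{BK}. The billiard map $T$ acts on the phase cylinder $\gamma\times[0,\pi]$. The second coordinate $\delta$ is the angle between the positive tangent and the outgoing velocity.

Let $\Omega_0$ be a geodesic disc with boundary curvature $k>0$. We always assume $|\beta|\ne k$, so that $\partial\Omega_0$ is not itself a trajectory. The billiard in $\Omega_0$ rotates each circle $\delta={\rm const}$ by an angle $t(\delta)$, with $t(0)=0$. In a \emph{weak} field, $|\beta|<k$, the function $t$ increases from $0$ to $2\pi$. In a \emph{strong} field, $|\beta|>k$, it has one critical point, and we denote the critical value by $2\pi\omega_*$.

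Bialy and Mironov conjectured that for $\beta\ne0$ the disc is the only integrable table, and not only in the algebraic sense \cite{BM1}; see also \cite{BMS}. They proved that a non-circular table has no integral polynomial in velocities for all but finitely many weak fields, first in the plane \cite{BM1} and then on the sphere and the hyperbolic plane \cite{BM2}. The analogous result for strong planar fields is due to Bialy, Mironov and Shalom \cite{BMS}, and in that setting Bhandari removed the exceptional fields \cite{Bh}. Outside the algebraic class, Bialy showed that in a weak field only discs have the whole phase cylinder foliated by invariant graphs \cite{B}. He asks in \cite[Question 1]{open} whether this remains true in a strong field.

Much more is known for $\beta=0$. Ellipses are locally rigid among integrable planar tables \cite{ADK}, \cite{KS}. Local results which use only a part of the phase cylinder were obtained in \cite{HKS}, \cite{Ko}, \cite{H}, and the preprints \cite{O1}, \cite{O2} give a proof of the near-boundary Birkhoff conjecture in the plane. In this paper we prove the local form of the magnetic conjecture.

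\begin{definition}
A periodic curve of period $q$ is a closed non-contractible continuous curve in the open phase cylinder, all of whose points are $q$-periodic with rotation number $a/q$, where $\gcd(a,q)=1$.
\end{definition}

\begin{theorem}\label{main}
Let $\Omega_0\subset\Sigma$ be a geodesic disc with boundary curvature $k>0$, and let $\beta\ne0,\pm k$. For every integer $q_0$ and every $c>0$ there exist $\nu$ and $\epsilon_0>0$ with the following property.

Let $\gamma$ be $\epsilon_0$-close to $\partial\Omega_0$ in the $C^\nu$ norm. Suppose that for every $q\ge q_0$ the magnetic billiard in $\Omega$ has a periodic curve of period $q$. If the field is strong, suppose also that the rotation numbers of these curves lie at distance at least $c$ from $\omega_*$. Then $\Omega$ is a geodesic disc.
\end{theorem}

The numerators of the rotation numbers are not prescribed. For instance, curves with rotation numbers $\pm1/q$, $q\ge q_0$, suffice, and these lie in a thin neighborhood of the boundary. The theorem includes the range $0<|\beta|\le1$ on the hyperbolic plane, which the methods of \cite{BM2} did not reach.

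By a \emph{foliated annulus} we mean a part of the phase cylinder which is continuously foliated by invariant non-contractible simple closed curves.

\begin{corollary}\label{annulus}
Let $\Omega_0$ and $\beta$ be as above, and let $0\le\delta_1<\delta_2\le\pi$. There exist $\nu$ and a $C^\nu$-neighborhood of $\Omega_0$ in which discs are the only tables whose strip $\delta_1<\delta<\delta_2$ lies in a foliated annulus.
\end{corollary}

Thus Bialy's question has a positive answer near every disc. For weak fields we also get a strengthening of the theorem of \cite{B}, in which closeness to a disc is not assumed.

\begin{corollary}\label{gap}
Let $\beta\neq0$, and let $\mathcal K$ be a $C^\infty$-compact family of tables whose boundary curvature exceeds $|\beta|$. There is $\delta_0>0$ such that a table from $\mathcal K$ is a disc as soon as the strip $\delta_0<\delta<\pi-\delta_0$ lies in a foliated annulus.
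\end{corollary}

\begin{remark}
We do not prove the conjecture for arbitrary tables far from a disc. The constants $\nu$ and $\epsilon_0$ come from a compactness argument and are not effective.
\end{remark}

To first order, a periodic curve of period $q$ removes those Fourier harmonics of the boundary which are multiples of $q$ (for $\beta=0$ see \cite{RR}). The harmonics $2,\dots,q_0-1$ remain free. In a strong field this difficulty is present even for totally integrable billiards: in the plane $|\omega_*|=\pi^{-1}\arcsin(k/|\beta|)$, so small periods do not occur at all. The obstruction is therefore nonlinear, and its order grows with $q_0$.

We find it in two steps. A sequence of counterexamples produces, after rescaling, a formal complex table with positive harmonics only. Let $n_0$ be its first harmonic and let $p$ be a large prime. A root of unity of order $n_0p$ is $p$-adically close to a root of order $n_0$, wherever it lies on the complex unit circle. This forces the periodic curve of period $n_0p$ to join two different periodic orbits of the complexified circular billiard. Their actions must then coincide, and we show that they do not.

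Throughout the paper we rescale the metric, and $\beta$ with it, and use a conformal coordinate $z$ in which
\begin{equation}\label{model}
ds=\frac{|dz|}{1+\kappa|z|^2},\qquad \Omega_0=\{|z|<1\},\qquad k=1-\kappa,\qquad -1<\kappa<1 .
\end{equation}
The curvature of $\Sigma$ is $4\kappa$. A nearby table is bounded by the curve $z=(1+f)e^{i\theta}$, where $f=\sum f_ne^{in\theta}$ is a small real function.

\section{\bf Larmor arcs and the billiard map}

We write a point as $r\zeta$ with $\zeta=e^{i\theta}$, and a direction at this point as $i\zeta u$ with $u=e^{i\varphi}$. Larmor curves are Euclidean circles or lines. By the conformal transformation rule for geodesic curvature, the Larmor curve with these initial data has Euclidean curvature
$$
\chi=\frac{\beta+\kappa r(u+u^{-1})}{1+\kappa r^2}.
$$

\begin{proposition}
Suppose that this curve arrives at the point $r_+x\zeta$, where $|x|=1$, $x\ne1$, in the direction $ix\zeta u_+$. Put
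$$
P=\frac{xr_+-r}{x-1},\qquad Q=\frac{xr-r_+}{x-1}.
$$
Then
\begin{equation}\label{chord}
(x-1)\chi PQ=\frac{xP}{u}-Qu,\qquad u_+=\frac{P}{Qu}.
\end{equation}
\end{proposition}

\begin{proof}
The chord is $\Delta=(x-1)\zeta P$, and $\overline\Delta=-(x-1)Q/(x\zeta)$. With $e=i\zeta u$, the equation of the circle is $\chi\Delta\overline\Delta=i(e\overline\Delta-\Delta/e)$, and the final direction is $\Delta/(e\overline\Delta)$. Substitution gives (\ref{chord}).
\end{proof}

Put $v=e^{i\delta}$. For the disc we have $P=Q=1$ and $u=v$. The first equation in (\ref{chord}) becomes $(xD-N)/((1+\kappa)v)=0$, where
$$
N(v)=v^2-\beta v-\kappa,\qquad D(v)=1-\beta v-\kappa v^2 .
$$
So the circular billiard is $(\zeta,v)\mapsto(\lambda(v)\zeta,v)$, with $\lambda=N/D=e^{it(\delta)}$. One computes
\begin{equation}\label{ND}
N-D=(1+\kappa)(v^2-1),\quad D(\pm1)=k\mp\beta,\quad
t'(\delta)=\frac{2(1+\kappa)(k-\beta\cos\delta)}{|D(e^{i\delta})|^2}.
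\end{equation}
In particular, $N$ and $D$ have no common zero. Since $|N|=|D|$ on the unit circle, they have no zeros there.

For a general table the tangent direction is $i\zeta\sigma(\zeta)$, where
$$
\sigma=\left(\frac{r+\zeta\partial_\zeta f}{r-\zeta\partial_\zeta f}\right)^{1/2},\qquad r=1+f(\zeta).
$$
Hence $T(\zeta,v)=(x\zeta,v_+)$, where $x$ solves (\ref{chord}) with $r_+=1+f(x\zeta)$ and $u=\sigma(\zeta)v$, and
\begin{equation}\label{vplus}
v_+=v\,\sigma(\zeta)\,\sigma(x\zeta)\,Q/P .
\end{equation}
If $f$ is $C^2$-small, the equation for $x$ is a $C^1$-small perturbation of a linear one, so its solution is unique. Moreover,
\begin{equation}\label{close}
\theta_+-\theta=t(\delta)+O(\|f\|_{C^1}),\qquad \delta_+-\delta=O(\|f\|_{C^1}).
\end{equation}
We use this lift of $T$ to define rotation numbers.

Larmor curves are the extremals of the action
$$
S=\int\Bigl(ds-\frac{\beta r^2\,d\theta}{2(1+\kappa r^2)}\Bigr).
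$$
On the space of Larmor arcs, $dS$ is the difference between the final and the initial values of the form
\begin{equation}\label{alpha}
\alpha=\frac{-\sin\varphi\,dr+(r\cos\varphi-\beta r^2/2)\,d\theta}{1+\kappa r^2}.
\end{equation}
Along $\gamma$ this form equals $\cos\delta\,ds$ plus a form independent of $\delta$. Therefore $T$ preserves $d\vartheta$, where
\begin{equation}\label{theta}
\vartheta=J(v)\ell(\zeta)\frac{d\zeta}{\zeta},\qquad J=v+\frac1v,\qquad
\ell=\frac{(1+\kappa)\bigl(r^2-(\zeta\partial_\zeta f)^2\bigr)^{1/2}}{1+\kappa r^2}.
\end{equation}

\section{\bf One-sided formal tables}

A \emph{one-sided table} is a formal series $g=\sum_{n\ge2}g_n\zeta^n$ with complex coefficients, substituted for $f$ in the formulas above. It is related to a real table as the semistandard map of Greene and Percival \cite{GP} is related to the standard map. Put
$$
\mathcal B=\Z\Bigl[\frac12,\beta,\kappa,\frac1{1+\kappa}\Bigr]\Bigl[v,\frac1{vN(v)D(v)}\Bigr].
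$$

\begin{proposition}\label{formal}
Equations (\ref{chord}) and (\ref{vplus}) define a formal map $T(\zeta,v)=(x\zeta,v_+)$, where $x=\lambda(v)+O(\zeta^2)$ and $v_+=v+O(\zeta^2)$ are series in $\zeta$ whose $n$-th coefficients lie in $\mathcal B[g_2,\dots,g_n]$. It has the following properties.
\begin{enumerate}[(A)]
\item In the ring of such series, $x-1$ is divisible by $v^2-1$, and $v_+-v$ is divisible by $(v^2-1)^2$.
\item For $n\ge2$, the coefficient of $\zeta^n$ in $v_+$ is the sum of
$$
v\bigl[n(1+\lambda^n)-(1+\lambda)(1+\lambda+\dots+\lambda^{n-1})\bigr]g_n
$$
and a polynomial in $g_2,\dots,g_{n-1}$ without constant term.
\item $T$ preserves $d\vartheta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have
$$
P=1+\sum g_n\frac{x^{n+1}-1}{x-1}\zeta^n,\qquad Q=1-\sum g_n\frac{x^{n}-x}{x-1}\zeta^n,
$$
and $\sigma^2=(P/Q)|_{x=1}$. At $\zeta=0$ the equation for $x$ is linear, with a coefficient invertible in $\mathcal B$. So it can be solved uniquely, order by order.

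At $x=1$ the expression $xP/u-Qu$ equals $\sigma Q|_{x=1}(v^{-1}-v)$. Hence (\ref{chord}) says that $x-1$ times an invertible series equals $v^2-1$. The factor $\sigma(\zeta)\sigma(x\zeta)Q/P$ equals $1$ at $x=1$ and is invariant under $(\zeta,x)\mapsto(x\zeta,1/x)$. Its $x$-derivative at $x=1$ therefore vanishes, and it is congruent to $1$ modulo $(x-1)^2$. This proves (A). The same factor is identically $1$ for $g=0$, and its part linear in $g_n$ gives (B).

For Laurent polynomials $f$ with small coefficients, $T$ depends holomorphically on these coefficients. The identity $T^*d\vartheta=d\vartheta$ holds for real $f$, hence for complex $f$, and in particular for polynomials $g$. Each order in $\zeta$ is a polynomial identity in finitely many $g_n$. This proves (C).
\end{proof}

\begin{definition}
A formal periodic curve of period $q$ is a pair of power series $\mathbf c(s)=(sU(s),V(s))$, with $U(0)=1$ and $V(0)=v_q$, such that $\lambda_q=\lambda(v_q)$ is a primitive $q$-th root of unity and
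$$
T(\mathbf c(s))=\mathbf c(\lambda_qs).
$$
\end{definition}

Since $\lambda(0)=-\kappa$ and $\lambda(\infty)=-1/\kappa$, the point $v_q$ is finite and $vND$ does not vanish at it. In components, the condition reads
\begin{equation}\label{inv}
V(\lambda_qs)-V(s)=v_+-v,\qquad \lambda_q\bigl(U(\lambda_qs)-U(s)\bigr)=U\cdot(x-\lambda_q),
\end{equation}
with the right-hand sides evaluated on $\mathbf c(s)$.

The two steps of the proof are the following theorems.

\begin{theorem}\label{limit}
Suppose that Theorem \ref{main} fails for some $\Omega_0$, $\beta$, $c$ and $q_0\ge3$. Then there is a one-sided table $g\ne0$ which has formal periodic curves of all periods $q\ge q_0$.
\end{theorem}

\begin{theorem}\label{rigid}
Let $-1<\kappa<1$ and $\beta\ne0,\pm k$. If a one-sided table $g$ has formal periodic curves of all sufficiently large periods, then $g=0$.
\end{theorem}

Theorem \ref{rigid} is proved in Sections \ref{asymmetry}--\ref{ends}, and Theorem \ref{limit} in Section \ref{scaling}.

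\section{\bf Proof of the main theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $q_0\ge3$. If the statement failed, Theorem \ref{limit} would produce a table which is forbidden by Theorem \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{annulus}]
Shrink the strip so that its closure lies in the open cylinder and $t'\ne0$ on it. By Moser's twist theorem, any prescribed finite set of Diophantine circles in the strip persists for tables $C^\nu$-close to $\Omega_0$. These circles confine orbits. Hence the rotation number $\omega$ of a leaf, which is a continuous function of the leaf, takes all values in a fixed interval. We choose this interval away from $\omega_*$. For all large $q$ its interior contains a reduced fraction $a/q$.

It remains to find a periodic leaf with this rotation number. The argument is standard; compare \cite{O1}. Lift the restrictions of $T$ to the leaves to a continuous family of homeomorphisms $F_b$ of the line, and put $H_b=F_b^q-{\rm id}-2\pi a$. If $\omega(b)\neq a/q$, then $H_b$ has everywhere the sign of $\omega(b)-a/q$. Suppose $\omega=a/q$ on an interval of leaves. Non-periodic points of these leaves are not recurrent, so $H_b\equiv0$ there by Poincar\'e recurrence. If there is no such interval, the closures of the non-empty sets $\{\omega<a/q\}$ and $\{\omega>a/q\}$ cover the interval of all leaves. They must meet, and $H_b\equiv0$ at a common point. Now Theorem \ref{main} applies.
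\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Otherwise there are non-circular tables $\Omega_j\to\Omega$ in $\mathcal K$ whose foliated annuli exhaust the open cylinder. The billiard maps are twist maps. The leaves are graphs by Birkhoff's theorem, and along any finite orbit segment on a leaf the second variation of the action with fixed ends is semidefinite. This property passes to all orbits of $\Omega$, so $\Omega$ has no conjugate points. By \cite{B}, a table with curvature greater than $|\beta|$ and without conjugate points is a disc. For large $j$ this contradicts Corollary \ref{annulus}.
\end{proof}

\section{\bf Asymmetry of the circular billiard}\label{asymmetry}

The following lemma is the only place where the condition $\beta\ne0$ is used.

\begin{lemma}\label{odd}
Let $\lambda_0=\lambda(v_0)$ be a root of unity, and let $\lambda'(v_0)\ne0$. Take $y=\lambda/\lambda_0-1$ as a coordinate at $v_0$, and put
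$$
G(y)=\int_0^y(J-J_0)\frac{d\lambda}{\lambda},\qquad J_0=J(v_0).
$$
Then the power series $G(y)-G(-y/(1+y))$ is not zero.
\end{lemma}

\begin{proof}
By (\ref{ND}),
$$
\lambda+\frac1\lambda=R(J):=2+\frac{(1+\kappa)^2(J^2-4)}{(1+\kappa)^2+\beta^2-\beta kJ-\kappa J^2}.
$$
At $J=\pm2$ the denominator equals $(k\mp\beta)^2\ne0$.

The substitution $y\mapsto-y/(1+y)$ is $\lambda\mapsto\lambda_0^2/\lambda$. If it preserves $G$, it takes $J$ to $2J_0-J$. Then
$$
R(2J_0-J)=\lambda_0^2/\lambda+\lambda/\lambda_0^2
$$
identically in $v$. The involution $v\mapsto1/v$ preserves $J$ and inverts $\lambda$. It follows that $\lambda_0^2=\pm1$ and $R(2J_0-J)=\lambda_0^2R(J)$.

If $\lambda_0^2=1$, the set $\{R=2\}=\{\pm2\}$ is symmetric about $J_0$. So $J_0=0$ and $R$ is even, which contradicts $\beta k\ne0$.

If $\lambda_0^2=-1$, then $R(\infty)=-\kappa-1/\kappa$ must be $0$ or $\infty$, so $\kappa=0$. Then $R$ has exactly one finite pole, and by symmetry this pole is $J_0$. But $R(J_0)=\lambda_0+1/\lambda_0=0$.
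\end{proof}

We denote the leading term of the series in Lemma \ref{odd} by $e(v_0)y^{m(v_0)}$.

\begin{remark}
For $\beta=0$ and $\lambda_0=-1$ the lemma is false. This exception corresponds to ellipses.
\end{remark}

\section{\bf Integrality of the coefficients}

Suppose that $g\ne0$ has formal periodic curves of all periods $q\ge q_0$. Let $g_{n_0}$ be its first non-zero coefficient. We may assume $q_0>n_0$. Fix one curve for each period, and write $U=\sum U_ls^l$, $V=\sum V_ls^l$. Changes of parameter $s\mapsto s(1+bs^l)$ with $q\mid l$ preserve (\ref{inv}), so we may arrange that
\begin{equation}\label{normal}
U_l=0\quad\text{for}\quad l=q,2q,3q,\dots
\end{equation}

Let $Z$ be the finite set of points $v$ at which $\lambda(v)$ is a primitive $n_0$-th root of unity. Let $K$ be the field generated by $\beta,\kappa,g_2,\dots,g_{q_0-1}$ and $Z$. Since $K$ is finitely generated, there is $n_1\ge q_0$ such that all roots of unity of order greater than $n_1$ have degree at least $3$ over $K$. Let $\OO_0\subset K$ be the ring generated by the same numbers, together with the following non-zero numbers and their inverses:
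\begin{gather*}
1+\kappa,\qquad k\pm\beta,\qquad g_{n_0},\qquad 1-(-\kappa)^n\quad(1\le n\le n_1),\\
v-\tilde v\quad(v,\tilde v\in Z,\ v\ne\tilde v),\qquad e(v)\quad(v\in Z,\ \lambda'(v)\ne0).
\end{gather*}

We write $\C_p$ for the completed algebraic closure of $\Q_p$ and $\OO$ for its ring of integers. We write $W\subset\OO$ for the ring of integers of the maximal unramified extension of $\Q_p$. Every element of $W$ is a unit or is divisible by $p$.

\begin{lemma}\label{embed}
For every sufficiently large prime $p$, the field generated over $K$ by the coefficients of $g$ and of the chosen curves can be embedded in $\C_p$ so that:
\begin{enumerate}[(A)]
\item $\OO_0\subset W$;
\item $v$, $N(v)$ and $D(v)$ are units if $v\in Z$, and also if $v=v_q$, where $p\nmid q$, or $q=p$, or $q=n_0p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (A) is the embedding argument of Lech and Cassels \cite{C}. Write $K=\Q(X_1,\dots,X_l,\xi)$, where the $X_i$ are algebraically independent and the minimal polynomial of $\xi$ is monic over $\Z[X]$. Choose a non-zero multiple $\Delta\in\Z[X]$ of its discriminant such that $\OO_0\subset\Z[X,\xi,1/\Delta]$. For large $p$, the polynomial $\Delta$ is non-zero at some point of $\mathbf F_p^l$. Lift this point to algebraically independent elements of $\Z_p$. Then $\xi$ becomes a root of a monic polynomial with unit discriminant, so $\xi\in W$.

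For (B), the equation $N=\lambda D$ reads
$$
(1+\kappa\lambda)v^2+\beta(\lambda-1)v-(\kappa+\lambda)=0 .
$$
If $\kappa+\lambda$ and $1+\kappa\lambda$ are units, then $v$ is a unit. In this case $D(v)$ and $N(v)=\lambda D(v)$ are units too. Otherwise (\ref{ND}) would give $v\equiv\pm1$ and then $k\mp\beta\equiv0$.

So a root of unity $\lambda$ can violate (B) only if $\lambda^{\pm1}\equiv-\kappa$. This requires the residue of $-\kappa$ to be non-zero. Its order $n_*$ is then prime to $p$ and greater than $n_1$. Among the roots occurring in (B), only $\lambda_{n_*}$ has a residue of order $n_*$. It has at least three conjugates over $K$, and their residues are distinct. We extend the embedding to $K(\lambda_{n_*})$ so as to avoid the two bad residues, and then extend it arbitrarily to the whole countable field.
\end{proof}

We fix such an embedding for a prime $p\equiv2\pmod3$ which is greater than $3$, than $q_0$, and than all the numbers $m(v)$, $v\in Z$. Until the end of Section \ref{ends}, absolute values are $p$-adic. Recall that $|\xi-1|=|p|^{1/(p-1)}$ for a primitive $p$-th root of unity $\xi$, while roots of unity of order prime to $p$ have distinct residues.

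\begin{proposition}\label{integral}
All coefficients $g_n$ lie in $\OO$.
\end{proposition}

\begin{proof}
This holds for $n<q_0$. Let $n\ge q_0$, and assume it for all smaller indices. We use the curve of period $q=n$ if $p\nmid n$, and the curve of period $q=p$ if $p\mid n$. Put $\varpi=\lambda_q-1$. In both cases
$$
|v_q^2-1|=|\varpi|,\qquad |\lambda_q^l-1|=|\varpi|\quad\text{for}\quad q\nmid l .
$$

1) We claim that $U_l\in\OO$ and $V_l\in\varpi\OO$ for $0<l<n$. Assume this below order $l$. By Proposition \ref{formal}(A) and Lemma \ref{embed}(B), the coefficients of $s^l$ in (\ref{inv}) give
$$
(\lambda_q^l-1)V_l\in\varpi^2\OO,\qquad
\lambda_q(\lambda_q^l-1)U_l-\lambda'(v_q)V_l\in\varpi\OO .
$$
If $q\nmid l$, the claim follows. If $q\mid l$, then $q=p$ and $v_q\equiv\pm1$. Hence $\lambda'(v_q)\equiv\pm2(1+\kappa)/(k\mp\beta)$ is a unit. The second relation gives $V_l\in\varpi\OO$, and $U_l=0$ by (\ref{normal}).

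2) Delete from $g$, $U$ and $V$ all terms of order at least $n$. Denote the resulting map, form (\ref{theta}) and curve by $T^\circ$, $\vartheta^\circ$ and $\mathbf c^\circ=(\zeta^\circ,V^\circ)$. They have integral coefficients, and
$$
T^\circ(\mathbf c^\circ(s))=\bigl(\zeta^\circ(\lambda_qs)(1+e_1s^n+\dots),\ V^\circ(\lambda_qs)+e_2s^n+\dots\bigr).
$$
As in step 1, $e_1\in\varpi\OO$ and $e_2\in\OO$. For the original table and curve, the coefficient of $s^n$ in $v_+-v$ vanishes by (\ref{inv}), since $\lambda_q^n=1$. Hence Proposition \ref{formal}(B) gives
\begin{equation}\label{e2}
e_2=-2n\,v_q\,g_n .
\end{equation}
If $p\nmid n$, this shows that $g_n\in\OO$.

3) Let $p\mid n$. Choose the sign so that $|v_q\mp1|=|\varpi|$, and put $y=v\mp1$. The form $(T^\circ)^*\vartheta^\circ-\vartheta^\circ$ is closed. Its pole along $\zeta=0$ cancels, and its coefficients lie in $\OO[[\zeta,y]]$. Its restriction to the line $y=0$ vanishes, because $T^\circ$ is the identity there. So it has a primitive
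$$
S^\circ=\sum_{l\ge1}b_l(\zeta)\frac{y^l}{l},\qquad b_l\in\OO[[\zeta]].
$$
On the curve $\mathbf c^\circ$ we have $y\in\varpi\OO[[s]]$. The numbers $|\varpi^l/l|$ tend to zero and do not exceed $|\varpi|$. Therefore $S^\circ(\mathbf c^\circ(s))\in\varpi\OO[[s]]$. Let $S_n$ be the $n$-th coefficient of this series.

The pull-backs of $\vartheta^\circ$ by $\mathbf c^\circ(s)$ and by $\mathbf c^\circ(\lambda_qs)$ have the same coefficient of $s^{n-1}ds$. Comparing this coefficient in $dS^\circ$, we get
$$
nS_n=J'(v_q)e_2+nJ(v_q)e_1 .
$$
By (\ref{e2}), $2(v_q-v_q^{-1})g_n=J(v_q)e_1-S_n\in\varpi\OO$. Since $|v_q-v_q^{-1}|=|\varpi|$, we conclude that $g_n\in\OO$.
\end{proof}

\section{\bf Two ends of a periodic curve and proof of Theorem \ref{rigid}}\label{ends}

Now take $q=n_0p$. Then $\lambda_q=\lambda_0\xi$, where $\lambda_0$ and $\xi$ are primitive roots of unity of orders $n_0$ and $p$. We have
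$$
\frac{\lambda(v)}{\lambda_0}-1=\frac{(1+\kappa\lambda_0)(v-v_0)(v-\tilde v_0)}{\lambda_0D(v)},\qquad v_0,\tilde v_0\in Z .
$$
So $v_q$ is congruent to one of these two points, say $|v_q-v_0|<1$. Put $d=1$ if $\tilde v_0\ne v_0$, and $d=2$ otherwise. There is a series $y\in W[[v-v_0]]$, with zero constant term and unit linear coefficient, such that
$$
\lambda/\lambda_0=1+y^d .
$$
We use $y$ as a coordinate on the disc $|v-v_0|<1$. Let $y_1$ be the coordinate of $v_q$, so that $1+y_1^d=\xi$. As in Lemma \ref{odd}, put
\begin{equation}\label{G}
G(y)=\int_0^y(J-J_0)\frac{d\lambda}\lambda=\sum_{l>d}c_l\frac{y^l}{l},\qquad c_l\in W .
\end{equation}
Since $\lambda_0-1$ is a unit, so are $v_0^2-1$ and $J'(v_0)$. Hence $c_{d+1}$ is a unit.

\begin{proposition}\label{two}
There is $y_2\ne y_1$ such that $(1+y_2^d)^p=1$ and $G(y_2)=G(y_1)$.
\end{proposition}

\begin{proof}
Write the first component of $T^q$ as $\zeta(1+\Phi)$. By Proposition \ref{integral}, $\Phi\in\OO[[\zeta,y]]$, and
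$$
\Phi(0,y)=(1+y^d)^q-1\equiv n_0y^{dp}+\dots\pmod p .
$$
The closed form $(T^q)^*\vartheta-\vartheta$ also has coefficients in $\OO[[\zeta,y]]$. Let $A=\sum A_{ab}\zeta^ay^b$ be its primitive vanishing at the origin. Then $(a+b)A_{ab}\in\OO$, so $A$ converges for $|\zeta|,|y|<1$. On the line $\zeta=0$ we have $dA=qJ\,d\lambda/\lambda$, that is,
\begin{equation}\label{A}
A(0,y)=qG(y)+qJ_0\log(1+y^d).
\end{equation}

Write the periodic curve as a graph $y=Y(\zeta)$, where $Y\in\C_p[[\zeta]]$ and $Y(0)=y_1$. The map $T^q$ is the identity on it. Therefore
\begin{equation}\label{oncurve}
\Phi(\zeta,Y(\zeta))=0,\qquad A(\zeta,Y(\zeta))=A(0,y_1).
\end{equation}

Choose $R_1,R_2<1$ in $|\C_p^*|$ with
$$
R_1^{n_0}>|\xi-1|,\qquad R_2^{dp}>\max(R_1,|p|).
$$
Then $|y_1|<R_2$. Let $\mathcal T$ be the Tate algebra of the disc $|\zeta|\le R_1$, and let $\mathcal A$ be that of the bidisc $|\zeta|\le R_1$, $|y|\le R_2$. On this bidisc the term $y^{dp}$ strictly dominates all other terms of $\Phi$. By the Weierstrass division and preparation theorems \cite[\S5.2]{BGR}, $\Phi$ is a unit times a monic polynomial $w\in\mathcal T[y]$, the roots of $w$ satisfy $|y|\le R_2$, and $\mathcal A/(\Phi)=\mathcal T[y]/(w)$.

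Substitution of $Y$ defines a homomorphism $\mathcal A/(\Phi)\to\C_p[[\zeta]]$. The ring $\mathcal T$ is a principal ideal domain. So the kernel is generated by the minimal polynomial $w_1\in\mathcal T[y]$ of $Y$, which is monic and divides $w$.

Suppose $\deg w_1=1$. Then $Y\in\mathcal T$ and its norm is at most $R_2$. Hence $v-v_0$, as a function of $\zeta$ on the curve, has norm less than $1$. By (\ref{inv}), $V_l=0$ for $0<l<n_0$, so the coefficient of $\zeta^{n_0}$ in this function is $V_{n_0}$. Thus $|V_{n_0}|R_1^{n_0}<1$. On the other hand, (\ref{inv}) and Proposition \ref{formal}(B) give
$$
(\lambda_q^{n_0}-1)V_{n_0}=v_q\Bigl[n_0(1+\lambda_q^{n_0})-(1+\lambda_q)\frac{\lambda_q^{n_0}-1}{\lambda_q-1}\Bigr]g_{n_0}.
$$
The right-hand side is congruent to the unit $2n_0v_qg_{n_0}$. So $|V_{n_0}|=|\xi-1|^{-1}$, which contradicts the choice of $R_1$.

Hence $\deg w_1\ge2$. Since $y_1$ is a simple zero of $\Phi(0,y)$, the polynomial $w_1(0,y)$ has a root $y_2\ne y_1$. The number $1+y_2^d$ is a $q$-th root of unity congruent to $1$, so it is a $p$-th root of unity. By (\ref{oncurve}), $A-A(0,y_1)$ lies in the kernel of the substitution, so it vanishes at $(0,y_2)$. The $p$-adic logarithm vanishes at roots of unity, and (\ref{A}) gives $G(y_2)=G(y_1)$.
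\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We show that Proposition \ref{two} is impossible. Put $R=|y_1|$, so that $|p|=R^{d(p-1)}$. Write $1+y_2^d=\xi^a$ with $0\le a<p$, and put $b=y_2/y_1$. Then $b^d\equiv a$ in the residue field. If $a=1$, then $d=2$ and $b=-1$. In all cases $b\not\equiv1$.

Case 1: $d=1$. The terms of (\ref{G}) with $p\mid l$ and $l\ge2p$ have absolute value at most $R^{p+1}$ at both points. If $c_p$ is a unit, the term $c_py_1^p(1-b^p)/p$ of $G(y_1)-G(y_2)$ has absolute value $R$. All other terms are at most $R^2$, so the difference is not zero.

If $c_p$ is not a unit, then $c_p/p\in W$. Up to an error at most $R^p$, we may then replace $G$ by its Taylor polynomial of degree $p-1$, whose coefficients are integral. If $a\ne p-1$, the term $c_2y_1^2(1-b^2)/2$ has absolute value $R^2$ and dominates. If $a=p-1$, then $y_2=-y_1/(1+y_1)$. The leading term $e(v_0)y^{m(v_0)}$ given by Lemma \ref{odd} has a unit coefficient, and $m(v_0)<p$. Hence $|G(y_1)-G(y_2)|=R^{m(v_0)}\ne0$.

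Case 2: $d=2$. Now $|p|=R^{2p-2}$. Up to an error at most $R^4$, the difference $G(y_1)-G(y_2)$ equals
$$
\frac{c_p}{p}\,y_1^p(1-b^p)+\frac{c_{2p}}{2p}\,y_1^{2p}(1-b^{2p})+\frac{c_3}{3}\,y_1^3(1-b^3).
$$
The absolute value of the first term is either $R^{2-p}$ or at most $R^p$. The second term vanishes if $a=1$. If $a\ne1$, its absolute value is either $R^2$ or at most $R^{2p}$. The third term has absolute value exactly $R^3$. Indeed, $b^3\equiv1$ would make $a\equiv b^2$ a primitive cube root of unity in $\mathbf F_p$, and there is none since $p\equiv2\pmod3$. So one of the three terms is strictly larger than the other two and than the error.

In both cases $G(y_1)\ne G(y_2)$. This contradiction shows that $g=0$.
\end{proof}

\begin{remark}
Arithmetic of roots of unity also enters Koval's work \cite{Ko} on ordinary billiards, where it is applied to a linear system. Here the $p$-adic argument is applied to the full nonlinear map.
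\end{remark}

\section{\bf Proof of Theorem \ref{limit}}\label{scaling}

We return to real tables and ordinary absolute values. By assumption there are non-circular tables $\Omega_j$, with $\|f\|_{C^j}<1/j$, which have the periodic curves required in Theorem \ref{main}. We omit the index $j$.

Changing the radius and the center of the reference disc changes $f$, to first order, by an arbitrary combination of $1,\cos\theta,\sin\theta$. By the implicit function theorem we may therefore choose, for each large $j$, a disc close to $\Omega_0$ for which
$$
f_0=f_{1}=f_{-1}=0 .
$$
We use the model (\ref{model}) for this disc. The parameters $\kappa,\beta$ now depend on $j$ and converge to their original values. We still have $f\ne0$, and $\|f\|_{C^l}\to0$ for each $l$. Below, the constants $C$ and $A$ may depend on the order of an expansion, but not on $j$ or $q$.

\subsection{Resonance equations}
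Let $\delta_*\in(0,\pi)$ be such that $t=t(\delta_*)=2\pi a/q$, where $a/q$ is a rotation number allowed in Theorem \ref{main}. By (\ref{ND}), $|t'(\delta_*)|\ge1/C$ and $\sin\delta_*\ge1/(Cq)$.

Multiplied by $(x-1)u$, the first equation in (\ref{chord}) is quadratic in $u$. Its coefficients are bounded and holomorphic in $(r,r_+,\tau)$, where $x=e^{i\tau}$. At $(1,1,t)$ it has the root $e^{i\delta_*}$, at which its derivative in $u$ is at least $1/(Cq)$ in absolute value. By Rouch\'e's theorem this root continues holomorphically to a polydisc of radius $1/(Cq^2)$, and it is the only root within distance $1/(Cq)$ of $e^{i\delta_*}$. By (\ref{chord}) and (\ref{alpha}), the action $S(r,r_+,\tau)$ of the corresponding arc is holomorphic with bounded gradient on this polydisc. At the center,
$$
S_r=S_{r_+}=\frac{\sin\delta_*}{1+\kappa},\qquad S_{r\tau}=S_{r_+\tau},\qquad S_{\tau\tau}=-\frac{S_r}{t'(\delta_*)} .
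$$

Put $L(\theta,\theta_+)=S(1+f(\theta),1+f(\theta_+),\theta_+-\theta)$. For a function $h$ on the circle write $h_\pm(\theta)=h(\theta\pm t)$, and define
$$
E[f,h](\theta)=\partial_2L(\theta-t+h_-,\theta+h)+\partial_1L(\theta+h,\theta+t+h_+).
$$
By (\ref{alpha}), $E$ is the speed $ds/d\theta$ times the difference between the cosines of the angles of incidence and reflection.

Expand $E=E_1+E_2+\cdots$ by Taylor's formula, jointly in $f$ and $h$. The homogeneous term $E_m$ is a polynomial in the values of $h,f,f',\dots,f^{(m)}$ at the points $\theta$ and $\theta\pm t$. By Cauchy's estimates its coefficients are at most $Cq^A$. The linear term is
$$
E_1=-S_{\tau\tau}(h_+-2h+h_-)+2S_rf'+S_{r\tau}\bigl(f(\theta-t)-f(\theta+t)\bigr).
$$

Let $\Pi$ denote averaging over the shifts by multiples of $2\pi/q$. On $\ker\Pi$ the operator $h\mapsto S_{\tau\tau}(h_+-2h+h_-)$ has an inverse of norm at most $Cq^3$. Hence there are unique $h^{[m]}$ and $\mu^{[m]}$, homogeneous of degree $m$ in $f$, such that
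\begin{equation}\label{lindstedt}
E\Bigl[f,\sum_{m\ge1}h^{[m]}\Bigr]=\sum_{m\ge1}\mu^{[m]},\qquad \Pi h^{[m]}=0,\qquad \Pi\mu^{[m]}=\mu^{[m]},
\end{equation}
as formal series. Each of them is a polynomial in the values of $f,\dots,f^{(m)}$ at the points $\theta+lt$, and the sum of the absolute values of its coefficients is at most $Cq^A$. Moreover, $\mu^{[1]}=2S_r\Pi f'$.

\begin{lemma}\label{resonance}
For each $M$ there are $C,A$ with the following property. If $q\ge q_0$ and $Cq^A\|f\|_{C^{M+1}}\le1$, then the periodic curve of period $q$ determines an angle $\delta_*$ as above, and
$$
\sup|\mu^{[1]}+\dots+\mu^{[M]}|\le Cq^A\|f\|_{C^{M+1}}^{M+1}.
$$
\end{lemma}

\begin{proof}
Let $(\theta_l,\delta_l)$ be the orbit of a point of the curve. By (\ref{close}), the angles $\delta_l$ differ from each other by at most $Cq\|f\|_{C^1}$. The mean step is $t=2\pi a/q$, so every step differs from $t$ by at most $Cq\|f\|_{C^1}$. The number $t$ is at distance at least $2\pi/q$ from $t(0)$ and $t(\pi)$, and it is bounded away from the critical value. So there is $\delta_*\in(0,\pi)$ with $t(\delta_*)=t$ and $|\delta_l-\delta_*|\le Cq\|f\|_{C^1}$. By connectedness it is the same for all points of the curve. The arcs of the orbit are therefore those described by $S$.

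Write $\theta_l=\theta+lt+h_l$, where the $q$-periodic sequence $h_l$ has zero mean. Then $|h_l|\le Cq^2\|f\|_{C^1}$. The phase $\theta$ depends continuously on the initial point and takes all values, because the curve is non-contractible. Regard $h_l$ as a function $h$ on the finite set $\{\theta+lt\}$. The reflection law says that $E[f,h]=0$ on this set.

We prove by induction on $M$ that, on this set, both $h-\sum_{m\le M}h^{[m]}$ and $\sum_{m\le M}\mu^{[m]}$ are $O(q^A\|f\|_{C^{M+1}}^{M+1})$. For $M=0$ this is the bound on $h_l$. For the inductive step, expand $E[f,h]$ to order $M$ and substitute the approximation of order $M-1$ into the nonlinear terms. With $\tilde h=h-\sum_{m\le M}h^{[m]}$ we obtain from (\ref{lindstedt})
$$
-S_{\tau\tau}(\tilde h_+-2\tilde h+\tilde h_-)+\sum_{m\le M}\mu^{[m]}=O\bigl(q^A\|f\|_{C^{M+1}}^{M+1}\bigr).
$$
Applying $\Pi$ and $1-\Pi$ gives the two estimates.
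\end{proof}

The expressions $\mu^{[m]}$ commute with rotations. Take the $n$-th Fourier coefficient in Lemma \ref{resonance}, where $n$ is a positive multiple of $q$, and divide by $2inS_r$. This gives
\begin{equation}\label{fourier}
\Bigl|f_n-\sum_{m=2}^M\ \sum_{l_1+\dots+l_m=n}c_q(l_1,\dots,l_m)f_{l_1}\cdots f_{l_m}\Bigr|\le Cq^A\|f\|_{C^{M+1}}^{M+1},
\end{equation}
where $|l_i|\ge2$ and $|c_q(l_1,\dots,l_m)|\le Cq^A|l_1\cdots l_m|^M$.

\subsection{Size of the harmonics}
Put
$$
b_n=\sup_{|l|\ge n}|f_l|,\qquad \epsilon=b_2,\qquad \rho=\max_{2\le n<q_0}|f_n|^{1/n}.
$$
We write $X\preceq Y$ if for every $\eta>0$ the inequality $X\le\epsilon^{-\eta}Y$ holds for all large $j$.

\begin{lemma}\label{decay}
For large $j$ we have $\rho^{q_0}\le\epsilon\le\rho^2$. Moreover, $b_n\preceq\rho^n$ for each fixed $n\ge2$.
\end{lemma}

\begin{proof}
As in \cite{ADK}, we cut the Fourier series at a small negative power of $\epsilon$. Since $f$ is eventually bounded in every $C^l$, the harmonics beyond $\epsilon^{-\eta}$ contribute less than any fixed power of $\epsilon$. So for fixed $n,A,M$,
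\begin{equation}\label{tail}
\sum_{|l|\ge n}|l|^A|f_l|\preceq b_n+\epsilon^M .
\end{equation}
In particular, $\|f\|_{C^l}\preceq\epsilon$ for every $l$.

Fix $n\ge q_0$ and $M\ge2$. For $n\le q\le\epsilon^{-\eta}$, with $\eta$ small, we estimate $f_q$ by (\ref{fourier}), using the curve of period $q$. For larger $q$ we have $|f_q|\le\epsilon^M$. In each product in (\ref{fourier}), the numbers $n_i=\min(|l_i|,n)$ have sum at least $n$. We group the products according to these numbers and apply (\ref{tail}). Since $\eta$ is arbitrary, and $|f_{-q}|=|f_q|$,
\begin{equation}\label{recursion}
b_n\preceq\epsilon^M+\sum_{m=2}^M\ \sum_{\substack{2\le n_i\le n\\ n_1+\dots+n_m\ge n}}b_{n_1}\cdots b_{n_m}.
\end{equation}
The terms containing a factor $b_n$ are at most $\epsilon b_n$, so they can be absorbed into the left-hand side.

It follows first that $b_{q_0}\preceq\epsilon^2$. Hence $\epsilon=\max_{2\le n<q_0}|f_n|$ for large $j$, which proves the first statement. For $n<q_0$ we have $b_n\le\rho^n+b_{q_0}$. Substituting this into (\ref{recursion}), with $M$ large, gives $b_{q_0}\preceq\rho^{q_0}+\rho^2b_{q_0}$. Thus $b_n\preceq\rho^n$ for $n\le q_0$. For $n>q_0$ the estimate follows from (\ref{recursion}) by induction.
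\end{proof}

\subsection{Passing to the limit}
Fix $q\ge q_0$ and a positive multiple $n$ of $q$, and take $M=n$ in (\ref{fourier}). A product containing a negative index has $\sum|l_i|\ge n+4$. By Lemma \ref{decay} and (\ref{tail}), the sum of all such products is $\preceq\rho^{n+4}$. The right-hand side of (\ref{fourier}) is $\preceq\rho^{2n+2}$. Therefore
\begin{equation}\label{leading}
f_n=\sum_{m\ge2}\ \sum_{\substack{l_1+\dots+l_m=n\\ l_i\ge2}}c_q(l_1,\dots,l_m)f_{l_1}\cdots f_{l_m}+O(\rho^{n+1}),
\end{equation}
where the sum is finite. Taking $q=n$, we see by induction that $f_n=O(\rho^n)$ for every $n\ge2$.

Pass to a diagonal subsequence along which all the limits
$$
g_n=\lim_{j\to\infty}f_n/\rho^n
$$
exist and, for each $q$, the numerator $a$ is eventually constant and $\delta_*$ converges. By the definition of $\rho$, the one-sided table $g=\sum g_n\zeta^n$ is not zero. The limit angle lies in $(0,\pi)$ and is not a critical point of $t$. The coefficients $c_q$ depend continuously on $\kappa,\beta,\delta_*$. So in the limit the numbers $g_n$ satisfy (\ref{leading}) without the remainder.

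Now substitute $f=g(s)$, $s=e^{i\theta}$, into (\ref{lindstedt}). The terms of degree $m$ are divisible by $s^{2m}$, so the sums converge in $\C[[s]]$. The series $\sum\mu^{[m]}$ contains only powers $s^n$ with $q\mid n$, and we have just shown that their coefficients vanish. Thus $h=\sum h^{[m]}$ solves $E[g,h]=0$.

Put $\zeta(s)=se^{ih(s)}$, $v_q=e^{i\delta_*}$ and $\lambda_q=e^{it}$. Evaluate the holomorphic root $u(r,r_+,\tau)$ on the chord from $\zeta(s)$ to $\zeta(\lambda_qs)$, and put $V(s)=u/\sigma(\zeta(s))$. Then (\ref{chord}) holds, so
$$
T(\zeta(s),V(s))=(\zeta(\lambda_qs),V_+(s))
$$
for some series $V_+$ with $V_+(0)=v_q$. The expression of $E$ through the cosines of the two angles is an identity between holomorphic functions of finitely many variables, so it survives formal substitution. Hence $E[g,h]=0$ gives $J(V_+(s))=J(V(\lambda_qs))$. Since $J'(v_q)\ne0$, we get $V_+(s)=V(\lambda_qs)$. So $(\zeta(s),V(s))$ is a formal periodic curve of period $q$. This completes the proof of Theorem \ref{limit}. \qed

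\begin{thebibliography}{99}

\bibitem{open} B. Albach et al., Open problems in billiards and quantitative symplectic geometry, section by M. Bialy, arXiv:2602.12896.

\bibitem{ADK} A. Avila, J. De Simoi, V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, Ann. of Math. 184 (2016), 527--558.

\bibitem{BK} N. Berglund, H. Kunz, Integrability and ergodicity of classical billiards in a magnetic field, J. Stat. Phys. 83 (1996), 81--126.

\bibitem{Bh} D. Bhandari, Polynomial rigidity of strong-field magnetic billiards, arXiv:2609.18937.

\bibitem{B} M. Bialy, On totally integrable magnetic billiards on constant curvature surface, Electron. Res. Announc. Math. Sci. 19 (2012), 112--119.

\bibitem{BM1} M. Bialy, A.E. Mironov, Algebraic non-integrability of magnetic billiards, J. Phys. A 49 (2016), 455101.

\bibitem{BM2} M. Bialy, A.E. Mironov, Algebraic non-integrability of magnetic billiards on the Sphere and Hyperbolic plane, arXiv:1802.06582.

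\bibitem{BMS} M. Bialy, A.E. Mironov, L. Shalom, Magnetic billiards: non-integrability for strong magnetic field; Gutkin type examples, arXiv:2001.02119.

\bibitem{BGR} S. Bosch, U. G\"untzer, R. Remmert, Non-Archimedean Analysis, Springer, 1984.

\bibitem{C} J.W.S. Cassels, An embedding theorem for fields, Bull. Austral. Math. Soc. 14 (1976), 193--198.

\bibitem{GP} J.M. Greene, I.C. Percival, Hamiltonian maps in the complex plane, Physica D 3 (1981), 530--548.

\bibitem{H} G. Huang, Interior caustics and rigidity near noncircular ellipses, arXiv:2610.24848.

\bibitem{HKS} G. Huang, V. Kaloshin, A. Sorrentino, Nearly circular domains which are integrable close to the boundary are ellipses, Geom. Funct. Anal. 28 (2018), 334--392.

\bibitem{KS} V. Kaloshin, A. Sorrentino, On the local Birkhoff conjecture for convex billiards, Ann. of Math. 188 (2018), 315--380.

\bibitem{Ko} I. Koval, Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse, arXiv:2111.12171.

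\bibitem{O1} OpenAI, Continuous phase foliations create analytic caustic collars, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, September 2026, github.com/openai/math.

\bibitem{RR} R. Ram\'irez-Ros, Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables, Physica D 214 (2006), 78--87.

\bibitem{RB} M. Robnik, M.V. Berry, Classical billiards in magnetic fields, J. Phys. A 18 (1985), 1361--1378.

\end{thebibliography}

\end{document}
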